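# The maximum modulus principle on topological surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a point-separating algebra of continuous functions on a topological surface satisfies the local maximum modulus principle only if it consists of holomorphic functions for some complex structure. No smoothness, openness or lightness is assumed, and the surface may be replaced by any locally compact subset of a surface. As a consequence, a topologically embedded surface in $\mathbb C^2$ is a complex curve if its complement is pseudoconvex, or if it is pluripolar. For surfaces, this removes the graph hypothesis from theorems of Hartogs and Shcherbina. It also removes the smoothness hypothesis from Stout's theorem on uniform algebras on surfaces.

## 1. Introduction

Let $X$ be a locally compact Hausdorff space. A *maximum modulus algebra* on $X$ is a complex algebra $A$ of continuous functions, containing the constants, such that every nonempty compact $K\subset X$ has nonempty boundary $\partial K$ in $X$ and
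$$\max_K|f|=\max_{\partial K}|f|\qquad(f\in A).$$
A locally closed subset $Z$ of a complex manifold is a *local maximum set* if, in coordinates near each of its points, the polynomials form a maximum modulus algebra on $Z$. In complex dimension two this is equivalent to local pseudoconvexity of the complement of $Z$ [Sl].

Such sets need not contain any analytic disc, even when they have topological dimension two [We]. This paper settles the problem of whether the maximum principle forces analytic structure on a *topological surface*.

### Previous results

**Algebras.** Rudin [Ru] proved that a maximum modulus algebra on a plane domain consists of holomorphic functions if it contains one nonconstant holomorphic function. Bear and Hile obtained the same conclusion, after a homeomorphism, if near each point some function of the algebra is open and light (see [J, Theorem B]). Here *light* means that the fibres are totally disconnected. Järvi [J] removed the openness assumption. Stout [St] proved that a uniform algebra whose maximal ideal space is a $C^1$ surface, and which has $C^1$ generators, is holomorphic off its Shilov boundary. The higher-dimensional result of Izzo, Samuelsson Kalm and Wold [ISW] also assumes $C^1$ generators.

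**Pseudoconcave sets.** Hartogs [Ha] proved that the graph of a continuous complex function is holomorphic if its complement is pseudoconvex. Pawlaschyk and Shcherbina [PS] treated continuous graphs of higher codimension. Valnegri [V] treated closed subsets of continuous graphs.

**Pluripolar sets.** Answering a question of Nishino, Shcherbina [Sh] proved that a continuous function with pluripolar graph is holomorphic. He extended this to continuous multifunctions with a bounded number of values.

Each of these results assumes differentiability or a function with small fibres. A topological surface provides neither. It can have positive volume in $\mathbb C^2$, and a priori all its linear projections could have large connected fibres.

### New results

Call $X$ *locally planar* if every point has a neighbourhood homeomorphic to a subset of $\mathbb R^2$. A *continuum* will mean a compact connected set with more than one point. Call $A$ *nondegenerate* if on every continuum in $X$ some $f\in A$ is nonconstant. Point-separating algebras are nondegenerate, and so are the algebras of Rudin, Bear–Hile and Järvi.

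**Theorem A.** *Let $A$ be a nondegenerate maximum modulus algebra on a locally planar, locally compact Hausdorff space $X$. Then $X$ is a surface without boundary, and it has a unique complex structure in which every $f\in A$ is holomorphic.*

**Corollary 1.** *Let $A$ be a uniform algebra whose maximal ideal space $M$ is homeomorphic to a subset of a surface, and let $\Gamma$ be its Shilov boundary. Then $M\setminus\Gamma$ is a Riemann surface, possibly empty or disconnected, on which $A$ is holomorphic. If $M$ is a surface with boundary, then $\Gamma\supset\partial M$. If $M$ is nowhere dense in a surface, then $\Gamma=M$.*

By a *complex curve* we mean a locally closed analytic set of pure dimension one.

**Theorem B.** *Every locally planar local maximum set in a complex manifold is a complex curve. In particular, a topological surface in $\mathbb C^2$ with locally pseudoconvex complement is a complex curve.*

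**Theorem C.** *Every locally pluripolar topological surface without boundary in a two-dimensional complex manifold is a complex curve.*

The embeddings in Theorems B and C are arbitrary topological embeddings and need not be locally flat. To my knowledge, all three theorems are new even for a topological disc.

### Method

Following [V], we replace pseudoconcavity by the local maximum property. The proof of Lemma 2 resembles the key step of [V], which adapts [PS]. There one traps a complex leaf between two neighbouring leaves. A holomorphic function vanishing on the two neighbours then removes them from the boundary in the maximum principle.

We apply a similar device before any leaves are known to exist. The leaves are replaced by continua in the fibres of an arbitrary $f\in A$, and the ordering supplied by a graph is replaced by planarity. This shows that only countably many fibres contain continua (§3). The nonplanarity of $K_{3,3}$ then makes the fibres locally finite (§4). For Theorem C we also adapt the hull argument of [Sh], which builds on a linking argument of Alexander.

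## 2. Quoted results

Besides the Jordan curve theorem and other textbook facts, we use the following.

**(T1) Theta curves.** If three arcs in $\mathbb R^2$ have the same two endpoints and are otherwise disjoint, then one of them lies, apart from its endpoints, inside the Jordan curve formed by the other two.

**(T2) van Kampen [vK].** Let $e_{ij}$ be a path in $\mathbb R^2$ from $x_i$ to $y_j$, for $1\le i,j\le3$. Then $e_{ij}\cap e_{i'j'}\ne\emptyset$ for some $i\ne i'$ and $j\ne j'$.

**(T3) Arc lifting [Wh, Ch. X].** Let $f$ be a light open continuous map of a compact metric space onto an arc $I$. Every point over an endpoint of $I$ is an endpoint of an arc that $f$ maps homeomorphically onto $I$.

**(T4) Bishop, Aupetit–Wermer (see [AW, Ch. 11]).** Let $\Delta$ be an open disc, and let $Y\subset\Delta\times\mathbb C$ project properly onto $\Delta$. Suppose that
$$\max_{Y\cap(D\times\mathbb C)}|P|=\max_{Y\cap(\partial D\times\mathbb C)}|P|$$
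for all closed discs $D\subset\Delta$ and all polynomials $P$. If the fibres of $Y$ have at most $m$ points over a Borel set of positive area, then all fibres have at most $m$ points.

**(T5) Stoïlow [Sto].** A light open continuous map from an open disc to $\mathbb C$ is a homeomorphism onto a plane domain followed by a nonconstant holomorphic function.

**(T6) Browder [B].** If $Y\subset\mathbb C^2$ is compact and polynomially convex, then $\check H^2(Y;\mathbb C)=0$.

## 3. Few fibres contain continua

We first reduce Theorem A to a local statement.

Suppose two complex structures make $A$ holomorphic. On any disc in $X$ some $f\in A$ is nonconstant, and off a discrete set it is a local coordinate for both structures. The identity map is therefore holomorphic off a discrete set, hence everywhere. This proves uniqueness, and shows that local complex structures glue.

The hypotheses pass to open subsets of $X$. A locally compact subset of the plane is locally closed, and an open disc is homeomorphic to $\mathbb R^2$. So in §§3–5 we may assume:

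> $X$ is a closed subset of $\mathbb R^2$, and $A$ is closed under locally uniform convergence.

The second condition is harmless because taking the closure preserves the hypotheses. Now $A$ is a Fréchet space, and $e^f\in A$ whenever $f\in A$. If $\Omega\subset\mathbb R^2$ is bounded and open and $x\in X\cap\Omega$, then $X\cap\partial\Omega\neq\emptyset$ and
$$|f(x)|\le\max_{X\cap\partial\Omega}|f|\qquad(f\in A).\tag{1}$$

**Lemma 2.** *Let $f,h\in A$. Let $P,Q\subset\mathbb R^2$ be disjoint closed round discs with $|h|\le\frac1{10}$ on $X\cap P$ and $|h-1|\le\frac1{10}$ on $X\cap Q$. Then at most two fibres of $f$ contain a continuum meeting both $P$ and $Q$.*

*Proof.* Suppose $K_1,K_2,K_3$ are such continua, with $f=c_i$ on $K_i$ and $c_1,c_2,c_3$ distinct. By Tietze's theorem, $\operatorname{Re}h$ extends to a continuous $u:\mathbb R^2\to\mathbb R$ with $u\le\frac1{10}$ on $P$ and $u\ge\frac9{10}$ on $Q$. For $\{i,j,k\}=\{1,2,3\}$, consider the disjoint compact sets
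$$M_i=K_i\cap\{u=\tfrac12\},\qquad E_i=P\cup Q\cup K_j\cup K_k .$$

*Step 1: $M_i$ lies in the unbounded component of $\mathbb R^2\setminus E_i$.* Suppose that $x\in M_i$ lies in a bounded component $\Omega$. Put $g=h(1-h)$. Then $|g|\le\frac18$ on $X\cap(P\cup Q)$. Since $\operatorname{Re}h(x)=\frac12$, we have $|g(x)|\ge\frac14$. The function
$$F_\nu=(f-c_j)(f-c_k)\,g^\nu\in A$$
vanishes on $K_j\cup K_k$, and $\partial\Omega\subset E_i$. So (1) gives
$$|c_i-c_j|\,|c_i-c_k|\,4^{-\nu}\le|F_\nu(x)|\le C\,8^{-\nu},$$
with $C$ independent of $\nu$. This is false for large $\nu$.

*Step 2: a theta curve.* Cover $M_i$ by the interiors of finitely many closed discs lying in the unbounded component of $\mathbb R^2\setminus E_i$. Join each disc to infinity by a polygonal ray in that component. The union $L_i$ of these discs and rays is a closed neighbourhood of $M_i$. It misses $E_i$, and all its components are unbounded.

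Let $N_i$ be the open $\varepsilon$-neighbourhood of $K_i$. By compactness, for small $\varepsilon$ the sets $N_i$ are pairwise disjoint and
$$N_j\cap L_i=\emptyset\quad(j\ne i),\qquad N_i\cap\{u=\tfrac12\}\subset L_i .$$
The connected open set $N_i$ contains a polygonal arc $\alpha_i$ from $P$ to $Q$ that meets $P\cup Q$ only at its endpoints. Prolong $\alpha_i$ along radii to the centres of $P$ and $Q$. The three resulting arcs $\beta_i$ form a theta curve.

By (T1), we may number them so that $\alpha_2$ lies inside the Jordan curve $\beta_1\cup\beta_3$. The function $u$ takes the value $\frac12$ on $\alpha_2$, so $\alpha_2$ meets a component of $L_2$. That component is unbounded and misses $\beta_1\cup\beta_3\subset P\cup Q\cup N_1\cup N_3$. This is a contradiction. ∎

For $f\in A$, let $\mathcal E(f)$ be the set of $c\in\mathbb C$ such that $f^{-1}(c)$ contains a continuum.

**Proposition 3.** *The set $\mathcal E(f)$ is countable for every $f\in A$.*

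*Proof.* Let $K$ be a continuum in a fibre of $f$. By nondegeneracy there are $p,q\in K$ and $h\in A$ with $h(p)=0$ and $h(q)=1$. So $K$ meets both members of a pair of discs $(P,Q)$, with rational centres and radii, that satisfies the hypothesis of Lemma 2 for some $h$. There are countably many such pairs, and each accounts for at most two values of $f$. ∎

## 4. Finite fibres

Say that $f\in A$ is *light at $x$* if some neighbourhood of $x$ in the fibre $f^{-1}(f(x))$ contains no continuum. This holds whenever $f(x)\notin\mathcal E(f)$.

**Lemma 4.** *If $f$ is light at $x$, then $x$ has arbitrarily small open neighbourhoods $V\subset X$ that $f$ maps properly onto open discs centred at $f(x)$. In particular, $f$ maps neighbourhoods of $x$ to neighbourhoods of $f(x)$.*

*Proof.* A totally disconnected compact metric space has a basis of open and closed sets. Hence $x$ has arbitrarily small relatively compact open neighbourhoods $W\subset X$ whose boundary misses $f^{-1}(f(x))$. Let $\Delta$ be an open disc centred at $f(x)$ and disjoint from $f(\partial W)$. Put $V=W\cap f^{-1}(\Delta)$. Then $f:V\to\Delta$ is proper, so $F=f(V)$ is nonempty and closed in $\Delta$.

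Suppose $F\ne\Delta$. Then some open disc, relatively compact in $\Delta$, misses $F$ and has a boundary point in $F$. After an affine change of $f$, we may assume that $0\in F$ and $F\subset\{|\zeta-1|\ge1\}$.

Let $\zeta=s+it\in F$ with $0<|\zeta|<\frac12$. We claim that
$$\operatorname{Re}(\zeta+\zeta^2)=s+s^2-t^2<0 .$$
For $s\le0$ this is clear. For $s>0$ we have $t^2\ge2s-s^2$, so the expression is at most $2s^2-s<0$.

For small $r>0$, the set $V\cap\{|f|\le r\}$ is compact, contains a zero of $f$, and has its boundary in $\{|f|=r\}$. On this set $e^{f+f^2}$ violates the maximum principle. Hence $F=\Delta$. ∎

**Proposition 5.** *If $f$ is light at $x$, then $f$ is open and has finite fibres on some open neighbourhood of $x$ in $X$.*

*Proof.* Take $V$ from Lemma 4, and normalise $f$ so that $f(x)=0$ and $f(V)=\{|c|<3\}$. Call a value $c$ *good* if $V\cap f^{-1}(c)$ contains no continuum. By Proposition 3, all but countably many values are good.

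*Step 1: a uniform bound for good fibres.* Let $K=V\cap\{|f|\le2\}$. Extend $f|_K$ to a continuous compactly supported function $\tilde f:\mathbb R^2\to\mathbb C$. Choose $\delta>0$ such that $|\tilde f(a)-\tilde f(b)|<\frac1{10}$ whenever $|a-b|\le\delta$. Partition $K$ into $n$ sets of diameter at most $\delta$. We claim that
$$\#\bigl(V\cap f^{-1}(c)\bigr)\le2n^3\qquad\text{for all good $c$ with $|c|<1$.}\tag{2}$$

Fix such a $c$. Choose $\theta$ so that the three segments
$$I_j=c+[0,1]\,e^{i(\theta+2\pi j/3)},\qquad j=1,2,3,$$
consist of good values. Only countably many $\theta$ are excluded. The set $V\cap f^{-1}(I_j)$ is a compact subset of $K$. The map $f$ from this set onto $I_j$ is light, and it is open by Lemma 4. By (T3), each point of $V\cap f^{-1}(c)$ is the initial point of three arcs in $K$, mapped homeomorphically onto $I_1,I_2,I_3$ respectively. Fix one such triple for each point.

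Suppose (2) fails. By the pigeonhole principle, there are distinct points $x_1,x_2,x_3$ in the fibre with the following property. If $\gamma_{ij}$ is the arc from $x_i$ over $I_j$ and $y_{ij}$ is its other endpoint, then for each $j$ the points $y_{1j},y_{2j},y_{3j}$ lie in the same set of the partition.

Put $y_j=y_{1j}$, and let $e_{ij}$ be $\gamma_{ij}$ followed by the straight segment from $y_{ij}$ to $y_j$. On that segment, $\tilde f$ stays within $\frac1{10}$ of the outer endpoint of $I_j$. Hence
$$\tilde f(e_{ij})\cap\tilde f(e_{i'j'})=\{c\}\quad\text{for }j\ne j',$$
and $x_i$ is the only point of $e_{ij}$ at which $\tilde f=c$. So $e_{ij}\cap e_{i'j'}=\emptyset$ whenever $i\ne i'$ and $j\ne j'$. This contradicts (T2) and proves (2).

*Step 2: every $c$ with $|c|<1$ is good.* Put $V_1=V\cap\{|f|<1\}$ and let $g\in A$. The set $Y=(f,g)(V_1)$ projects properly onto the unit disc. It satisfies the maximum condition in (T4), because $V\cap f^{-1}(D)$ is compact and has its boundary in $f^{-1}(\partial D)$.

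By (2) and (T4), $g$ takes at most $2n^3$ values on each fibre of $f|_{V_1}$. So $g$ is constant on every continuum in such a fibre. Since $g$ was arbitrary and $A$ is nondegenerate, there are no such continua.

Thus (2) holds for all $|c|<1$, and $f$ is open on $V_1$ by Lemma 4. ∎

## 5. Proof of Theorem A

**Proposition 6.** *If some $f\in A$ is light at $x$, then $x$ is an interior point of $X$ in $\mathbb R^2$, and a neighbourhood of $x$ has a complex structure in which $A$ is holomorphic.*

*Proof.* By Proposition 5, there is an open round disc $B$ centred at $x$ such that $f$ is open and has finite fibres on $X\cap B$.

*Step 1: every $y\in X\cap B$ is surrounded by arbitrarily small Jordan curves in $X$.* We may assume $f(y)=0$. Let $B'\subset B$ be a small open disc centred at $y$ in which $f$ has no other zero. By Lemma 4, $f$ maps some neighbourhood $V\subset X\cap B'$ of $y$ properly onto a disc $\{|c|<r_0\}$.

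Fix $0<r<r_0$. Applying (T3) to successive half circles, we get a path $\sigma:[0,\infty)\to V$ with $f(\sigma(t))=re^{it}$. The fibres are finite, so $\sigma(t_1)=\sigma(t_2)$ for some $t_1<t_2$. Such differences $t_2-t_1$ are multiples of $2\pi$, so we may choose the smallest one. Then $J_r=\sigma([t_1,t_2])$ is a Jordan curve. Let $\Omega_r\subset B'$ be its inside.

Suppose $y\notin\Omega_r$. Then $f$ has no zero on $X\cap\overline{\Omega_r}$, and $|f|=r$ on $\partial\Omega_r$. If $X\cap\Omega_r$ were nonempty, the maximum or the minimum of $|f|$ on $X\cap\overline{\Omega_r}$ would be attained in $\Omega_r$. This is impossible because $f$ is open and has no zero there. So $\Omega_r$ is a component of $\mathbb R^2\setminus X$.

There are only countably many such components, and the curves $J_r$ are pairwise disjoint. Hence $y\in\Omega_r$ for all but countably many $r$.

*Step 2: $B\subset X$.* Otherwise take $a\in B\setminus X$, and let $y$ be the first point of $X$ on the segment from $a$ to $x$. By Step 1, some Jordan curve in $X$ has $y$ inside and $a$ outside. It must cross the half-open segment $[a,y)$, which misses $X$. This is a contradiction.

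*Step 3: the complex structure.* Now $f$ is light and open on the disc $B$. By (T5), a homeomorphism identifies $B$ with a plane domain on which $f$ is holomorphic and nonconstant. By Rudin's theorem, stated in §1, all of $A$ is holomorphic there. ∎

*Proof of Theorem A.* Let $R$ be the set of points at which some $f\in A$ is light. By Propositions 5 and 6 and uniqueness, $R$ is open in $\mathbb R^2$ and has a complex structure in which $A$ is holomorphic. It remains to show that $\Sigma=X\setminus R$ is empty.

For every $f\in A$, the set $f(\Sigma)\subset\mathcal E(f)$ is countable. So $f$ is constant on every continuum in $\Sigma$. By nondegeneracy, $\Sigma$ contains no continuum.

The set $R$ has countably many components. For each of them, the functions constant on it form a proper closed subspace of the Fréchet space $A$. By Baire's theorem, some $f\in A$ is nonconstant on every component of $R$.

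Suppose a fibre of this $f$ contains a continuum $K$. The fibres of $f|_R$ are discrete and $K$ has no isolated points, so $K\cap R=\emptyset$. Then $K\subset\Sigma$, which is impossible. Thus $f$ is light at every point, and $R=X$. ∎

*Proof of Corollary 1.* Rossi's local maximum modulus principle [Ro] says that $A$ is a maximum modulus algebra on $M\setminus\Gamma$. It separates points, so Theorem A applies. The last two assertions follow from invariance of domain. ∎

## 6. Local maximum sets and removable singularities

*Proof of Theorem B.* The statement is local. We may assume that $Z$ is closed in an open set $U\subset\mathbb C^N$ and that the polynomials form a maximum modulus algebra on $Z$. They separate points. By Theorem A, $Z$ is a Riemann surface and the inclusion $Z\to U$ is holomorphic. This map is injective and proper. By Remmert's proper mapping theorem, its image is analytic of pure dimension one. ∎

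By Rossi's principle, $\widehat K\setminus K$ is a local maximum set for every compact $K\subset\mathbb C^N$, where $\widehat K$ is the polynomial hull. Thus $\widehat K\setminus K$ is a complex curve wherever it is locally planar. If it contains no analytic disc, then none of its nonempty open subsets embeds in a surface.

We also obtain Hartogs' theorem on singularity sets for topological surfaces.

**Corollary 7.** *Let $S$ be a connected topological surface, closed in a two-dimensional complex manifold $M$. Either $S$ is a complex curve, or every holomorphic function on $M\setminus S$ extends holomorphically to $M$.*

*Proof.* A closed set of topological dimension at most two in a four-manifold is nowhere dense and does not separate any connected open set [HW, Ch. IV]. Let $F$ be holomorphic on $M\setminus S$. Let $E\subset S$ be the closed set of points near which $F$ has no holomorphic extension. Local extensions are unique, so $F$ extends to $M\setminus E$.

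Let $B$ be a coordinate ball, and let $H\subset B\setminus E$ be a Hartogs figure with associated polydisc $\widetilde H\subset B$. The extension of $F|_H$ to $\widetilde H$ agrees with $F$ on the connected set $\widetilde H\setminus E$. Hence $\widetilde H\cap E=\emptyset$. This shows that $B\setminus E$ is pseudoconvex.

By Theorem B, $E$ is empty or a complex curve, and by Theorem A it is a surface without boundary. By invariance of domain, $E$ is open in $S$. It is also closed, so $E=\emptyset$ or $E=S$. ∎

## 7. Pluripolar surfaces

*Proof of Theorem C.* The statement is local. We may assume that $S$ is homeomorphic to $\mathbb R^2$ and lies in a ball of $\mathbb C^2$. We may also assume that $S\subset\{\varphi=-\infty\}$, where $\varphi\not\equiv-\infty$ is plurisubharmonic on that ball.

The set $\{\varphi=-\infty\}$ is polar in $\mathbb R^4$, so its Hausdorff dimension is at most two [AG, §5.9]. Hence it has Lebesgue measure zero and topological dimension at most two [HW, Ch. VII].

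By Theorem B, it suffices to show that the polynomials form a maximum modulus algebra on $S$. Suppose they do not. After multiplying by a constant, we get a compact $K\subset S$ and a polynomial $P$ with
$$\max_K\operatorname{Re}P>\max_{\partial K}\operatorname{Re}P .$$

*Step 1: a coordinate with a strict local maximum on $S$.* For $\xi\in\mathbb C^2=\mathbb R^4$, put
$$\psi(\xi)=\operatorname{Re}P(\xi)+\eta|\xi|^2-a\cdot\xi .$$
If $\eta>0$ and $a\in\mathbb R^4$ are small, then $\psi|_K$ attains its maximum at a point $p\notin\partial K$. Since $K$ has measure zero, so does its image under the smooth map $\nabla(\operatorname{Re}P+\eta|\xi|^2)$. We choose $a$ outside this image, so that $\nabla\psi(p)\ne0$.

The polynomial $\psi(\xi)-\psi(p)-\eta|\xi-p|^2$ is pluriharmonic. It therefore equals $\operatorname{Re}Q$ for a holomorphic polynomial $Q$ with $Q(p)=0$ and $dQ(p)\ne0$. Moreover $\operatorname{Re}Q<0$ on $K\setminus\{p\}$.

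Choose holomorphic coordinates $(z,w)$ centred at $p$ with $z=Q$, and use them from now on. Take a closed ball $B$ about $0$ inside a larger coordinate ball $B'$ on which $\varphi$ is defined. If $B$ is small, then $T=S\cap B=K\cap B$ is compact and $\operatorname{Re}z<0$ on $T\setminus\{0\}$. For small $\varepsilon>0$, the nonempty compact convex set
$$L=B\cap\{\operatorname{Re}z\le-\varepsilon\}$$
contains $T\cap\partial B$. So $U=T\setminus L$ is a nonempty open subset of $S\cong\mathbb R^2$, and therefore
$$H^2_c(U;\mathbb C)\ne0.\tag{3}$$

*Step 2: the added hull is pluripolar* (cf. [Sh, Lemma 2]). Let $Y\subset B$ be the polynomial hull of $T\cup L$. It coincides with the hull with respect to plurisubharmonic functions on $B'$ [Hö, Theorem 4.3.4]. Since $\varphi=-\infty$ on $T$, for every $y\in Y$ and $t>0$ we have
$$\operatorname{Re}z(y)+t\varphi(y)\le-\varepsilon+t\max_B\varphi .$$
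If $\varphi(y)>-\infty$, letting $t\to0$ gives $y\in L$. Hence $Y\setminus L\subset\{\varphi=-\infty\}$, and $\dim(Y\setminus L)\le2$.

*Step 3: cohomology.* We use Čech cohomology with complex coefficients. Since $L$ is contractible, (T6) gives
$$H^2_c(Y\setminus L)\cong\check H^2(Y,L)\cong\check H^2(Y)=0 .$$
The set $U$ is closed in $Y\setminus L$, so there is an exact sequence
$$H^2_c(Y\setminus L)\longrightarrow H^2_c(U)\longrightarrow H^3_c\bigl(Y\setminus(L\cup U)\bigr).$$
The last group vanishes by the dimension bound. Hence $H^2_c(U)=0$, contradicting (3). ∎

## 8. Sharpness and scope

Nondegeneracy cannot be dropped from Theorem A. The continuous functions on $\mathbb R^2$ that depend only on the first coordinate form a maximum modulus algebra containing nonconstant real functions. In fact, nondegeneracy is necessary for the conclusion whenever $A$ is nonconstant on each component of $X$.

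Local planarity cannot be weakened to topological dimension two, by Wermer's example [We]. The curves in Theorems B and C need not be smooth, since the cusp $w^2=z^3$ is a topological surface. Theorem C is false in $\mathbb C^3$, where every subset of a complex hyperplane is pluripolar.

Lemma 2 and Proposition 5 depend on plane topology. We make no claim about the corresponding questions for topological submanifolds of real dimension greater than two.
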